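\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,mathtools,booktabs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\MM}{M^{\mathrm{NA}}}
\newcommand{\JJ}{J^{\mathrm{NA}}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newtheorem{thm}{Theorem}[section]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
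\newtheorem{setup}[thm]{Set-up}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title[K-stable manifolds without cscK metrics]{K-stable manifolds without cscK metrics\\ in every dimension at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq2$ we construct a smooth polarized $n$-fold with trivial automorphism group which is K-stable and carries no constant scalar curvature K\"ahler metric. The examples remain K-stable when test configurations are allowed real polarizations. Thus the Yau--Tian--Donaldson conjecture fails already for surfaces, and it is repaired neither by excluding automorphisms nor by admitting real polarizations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The proposal that canonical K\"ahler metrics are detected by algebraic stability is due to Yau \cite{Yau93}, Tian \cite{Tia97} and Donaldson \cite{Don02}. For constant scalar curvature K\"ahler (cscK) metrics it reads as follows.

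\begin{conj}[Yau--Tian--Donaldson]\label{conj:ytd}
The class $c_1(L)$ of a smooth polarized complex projective variety $(Z,L)$ contains a cscK metric if and only if $(Z,L)$ is K-polystable.
\end{conj}

K-polystability is tested on normal ample test configurations of all exponents. If $\Aut(Z)$ is finite, it is the same as K-stability: every nontrivial test configuration has positive Donaldson--Futaki invariant.

\subsection{History of the conjecture}\leavevmode

\medskip\noindent\textbf{Positive results.} A cscK manifold is K-polystable \cite{Sto09,BDL20}. The converse holds for anticanonically polarized Fano manifolds \cite{CDS15,Tia15}. It also holds for surfaces with $-K_Z\cdot L>0$ and $3K_Z^2L^2>2(K_Z\cdot L)^2$; see \cite{ZZ26} and the references there. For arbitrary polarizations, the existence of a cscK metric has been characterized by strengthened stability conditions \cite{BJ25,DZ25}, and by Trusiani in terms of uniform K-stability \cite{Tru26}.

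\medskip\noindent\textbf{Liu's fivefold.} Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{ACG+08} found projective bundles on which extremal metrics are obstructed by an irrational double root of a polynomial. Building on this idea, Liu \cite{Liu26} disproved Conjecture~\ref{conj:ytd}. His example is a $\PP^1$-bundle over a product of four curves, and its connected automorphism group is $\mathbb C^*$. That torus is essential to his proof of K-polystability.

\medskip\noindent\textbf{Remaining questions.} Liu asked whether the conjecture holds in the absence of continuous automorphisms \cite[Section~1.3]{Liu26}. Tian and Zhang raise the same problem, and mention a five-dimensional candidate which they have not fully verified and do not present \cite[Section~1]{TZ26}. They also show that Liu's fivefold has a nonproduct test configuration with a \emph{real} polarization and vanishing invariant. They therefore suggest that such configurations be included in the definition of stability \cite[Section~1 and Question~6.1]{TZ26}. Finally, we know of no earlier counterexample in dimension less than five.

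\subsection{The counterexamples}

We address these three points together.

\begin{alphthm}[The counterexamples]\label{thm:A}
For every $n\geq2$ there are a smooth complex projective $n$-fold $Z$ of general type and an ample line bundle $L$ on $Z$ with the following properties.
\begin{enumerate}
\item The group $\Aut(Z)$ is trivial.
\item The pair $(Z,L)$ is K-stable.
\item The class $c_1(L)$ contains no extremal K\"ahler metric, and in particular no cscK metric.
\end{enumerate}
There are also examples satisfying \textup{(2)} and \textup{(3)} for which $K_Z$ is ample.
\end{alphthm}

Every polarized curve has a cscK metric, so the range of dimensions is optimal. The surface with ample canonical class is a double cover of a rational surface. The surface without automorphisms is obtained by blowing up one point of it. The examples of higher dimension are products of these surfaces with curves of large genus.

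\subsection{The equality case}

We prove K-stability in a stronger form. Real test configurations, the non-Archimedean Mabuchi functional $\MM$, and the norm $\JJ$ are recalled in Section~\ref{sec:prelim}.

\begin{alphthm}[Stability for real polarizations]\label{thm:B}
For the pairs $(Z,L)$ of Theorem~\ref{thm:A}, every real test configuration satisfies $\DF\geq\MM\geq0$, and $\MM=0$ only if it is trivial.
\end{alphthm}

Hence Conjecture~\ref{conj:ytd} is still false if real polarizations are admitted, as they are in \cite{TZ26} and in the transcendental theory of \cite{DR17,SD18}.

\subsection{The Donaldson--Futaki quotient}

The stability in Theorem~\ref{thm:B} has no margin.

\begin{alphthm}[Failure of uniformity and of openness]\label{thm:C}
Let $(Z,L)$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item The infimum of $\DF/\JJ$ over all nontrivial test configurations is zero.
\item There is a rational divisor class $I$ such that $(Z,L+\epsilon I)$ is K-unstable for all small rational $\epsilon>0$.
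\end{enumerate}
\end{alphthm}

Hattori constructed K-stable but not uniformly K-stable log pairs and deminormal surfaces, and conjectured that there are normal varieties with this property \cite[Conjecture~7.6]{Hat26}. Theorems~\ref{thm:B} and~\ref{thm:C} provide smooth ones.

\subsection{Sketch of the proofs}

Negative curves of high genus can destabilize a surface \cite{Ros06,PR09}. For the deformation to the normal cone of a single curve, the invariant is a rational cubic polynomial in the parameter, which cannot have an irrational double root. We use instead a chain $D=D_1+D_2+D_3$ of three such curves.

A test configuration determines a concave path of nef classes, and $\MM$ is bounded below by an integral along this path. The orders of vanishing along $D_i$ are recorded by convex functions $f_i$ of one variable. By the Hodge index theorem, all other base loci only increase the integral. What is left is an explicit convex functional $\cR(f_1,f_2,f_3)$. Our numerical data make $\cR$ nonnegative, with a single ray of relevant zeros, on which the slopes of $f_1$ and $f_2$ have an irrational ratio. A real polarization can move the break points of the $f_i$, but their slopes are always rational. So the ray can be approached but never reached.

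Several ingredients have precedents. The aim of an irrational minimizer comes from \cite{ACG+08,Liu26}. Flag ideals and the use of log discrepancies come from \cite{RT07,Oda12,BHJ17}. Our paths are algebraic versions of the test curves of \cite{RWN14}, and integral formulas for energy and entropy in that language appear in \cite{DX22,Xia23}. The functional $\cR$ is analogous to Donaldson's toric functional \cite{Don02}. Condition (P4) below resembles the solvability condition for the J-equation on a surface \cite{SW08}. No result of \cite{Liu26} is used.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects definitions and known results, and Section~\ref{sec:surface} constructs the varieties. Section~\ref{sec:paths} passes from test configurations to paths of nef classes. Section~\ref{sec:comparison} reduces the problem to the functional $\cR$, which is minimized in Section~\ref{sec:reduced}. Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:A} are proved in Sections~\ref{sec:B}, \ref{sec:C} and~\ref{sec:A}.

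\section{Preliminaries}\label{sec:prelim}

We work over $\mathbb C$ and often omit pullbacks from the notation.

\subsection{Test configurations}

Let $Z$ be a smooth projective $n$-fold and $L$ an ample $\mathbb Q$-divisor. Put
\[
V=L^n,\qquad c=nK_Z\cdot L^{n-1}/V.
\]
By a \emph{test configuration} we mean a normal ample algebraic test configuration of any exponent, with its polarization divided by the exponent. We compactify it over $\PP^1$ in the usual way and write $\tau$ for the coordinate on $\PP^1$.

\begin{defn}
A \emph{real test configuration} for $(Z,L)$ is a pair $(\cZ,\cL)$. Here $\cZ\to\PP^1$ is the compactified total space of a normal projective algebraic test configuration for $Z$, and $\cL\in N^1(\cZ)_{\mathbb R}$ is a relatively nef class which restricts to $L$ on the general fiber. We set
\[
V\cdot\DF=K_{\cZ/\PP^1}\cdot\cL^n-\frac{c}{n+1}\cL^{n+1},
\qquad
V\cdot\MM=V\cdot\DF-(\cZ_0-\cZ_{0,\mathrm{red}})\cdot\cL^n .
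\]
\end{defn}

For test configurations these are the usual invariants \cite{BHJ17}. Clearly $\DF\geq\MM$. The number $\MM$ is unchanged if we pull back to a higher model or add a multiple of $\cZ_0$ to $\cL$. We may therefore assume that $(\cZ,\cL)$ is in \emph{standard form}. This means that $\cZ$ is smooth, that $\rho\colon\cZ\to Z\times\PP^1$ is an equivariant projective morphism which is an isomorphism away from $\tau=0$, and that
\[
\cL=\rho^*L-E
\]
for a $\rho$-exceptional $\mathbb R$-divisor $E$. By the negativity lemma, $E$ is effective. In standard form we have
\[
\JJ=-\frac{\cL^{n+1}}{(n+1)V}.
\]
The configuration is \emph{trivial} if $E=0$. If the original class is relatively ample, this says that the original total space is $Z\times\PP^1$ with the trivial action on $Z$.

We call a standard form \emph{rational} if $E$ is a $\mathbb Q$-divisor and $\cL$ is relatively semiample. The rational standard forms are exactly those that come from test configurations, which are recovered as relatively ample models.

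Since $Z\times\PP^1$ is smooth, there is an exceptional $\mathbb Q$-divisor $E'$ with $\rho^*L-E'$ relatively ample. Perturbing $(1-\epsilon)E+\epsilon E'$, we see that every standard form $(\cZ,E)$ is a limit of rational ones $(\cZ,E_j)$ on the same model. Both $\MM$ and $\JJ$ are polynomials in the coefficients of $E$, so they converge along this sequence.

For a valuation $v$ of $\mathbb C(Z)$, let $\hat v(\sum_j h_j\tau^j)=\min_j(v(h_j)+j)$ be its Gauss extension. On a normal test configuration, the valuation attached to a component of the central fiber is a multiple of some $\hat v$, with $v$ divisorial or trivial \cite[Section~4]{BHJ17}.

\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \cite[Section~7]{BHJ17} The normalized base change of a test configuration, of sufficiently divisible degree $d$, has Donaldson--Futaki invariant $d\MM$ and norm $d\JJ$.
\item \cite{BDL20,BHJ19} If $\Aut(Z)$ is finite and $c_1(L)$ contains a cscK metric, then there is $\delta>0$ such that $\DF\geq\delta\JJ$ for all test configurations.
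\end{enumerate}
\end{thm}

\subsection{Positivity}

For real divisor classes we write $P\leq Q$ if $Q-P$ is pseudoeffective. Products of nef classes are monotone for this order. On a smooth projective $m$-fold we use the following facts; see \cite[Section~1.6, Theorem~2.2.15 and Theorem~11.4.4]{Laz04}.
\begin{itemize}
\item \emph{Hodge index.} If $R$ is nef and $R^m>0$, then $(x\cdot R^{m-1})^2\geq R^m(x^2\cdot R^{m-2})$ for all classes $x$. The function $P\mapsto(P^m)^{1/m}$ is concave on the nef cone.
\item \emph{Siu's inequality.} If $P,Q$ are nef, then $\vol(P-Q)\geq P^m-mP^{m-1}\cdot Q$.
\item \emph{Fujita approximation.} If $P$ is big, then there are nef classes $P'\leq P$ on smooth birational models with $P'^m$ arbitrarily close to $\vol(P)$.
\end{itemize}

\section{The surface and its products}\label{sec:surface}

\begin{setup}\label{setup:data}
We fix the following numbers, where $\gamma_i=\ell_i-\beta_i$.
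\[
\begin{array}{c|ccccc}
i&\ell_i&\beta_i&\gamma_i&e_i&w_i\\ \hline
1&665/2&-114&893/2&15&10+\sqrt5\\
2&3221/9&-5449/27&15112/27&60&6\\
3&10&1&9&1&1+3\sqrt5
\end{array}
\]
We also put $k_1=3$, $k_2=1$ and $\square=\prod_{i=1}^3[0,w_i]$.
\end{setup}

\begin{prop}\label{prop:surface}
There are a smooth projective surface $X$ of general type with $H^1(X,\cO_X)=0$, an ample $\mathbb Q$-divisor $L$, and a simple normal crossing divisor $D$ with three irreducible components $D_1,D_2,D_3$, such that the following hold.
\begin{itemize}
\item[(P1)] We have $D_i^2=-108e_i$, $L\cdot D_i=108\ell_i$ and $(K_X+D_i)\cdot D_i=108\gamma_i$. Moreover $D_i\cdot D_{i+1}=108k_i$ and $D_1\cdot D_3=0$.
\item[(P2)] We have $L^2=2K_X\cdot L$, that is, $c=1$.
\item[(P3)] The class $L-\sum a_iD_i$ is ample for every $a\in\square$.
\item[(P4)] The class $\Theta=L-K_X-\sum(w_i+1)D_i$ is ample, and $\Theta\cdot L<3\Theta^2$.
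\item[(P5)] There is a rational class $I$ with $I^2=I\cdot D_i=0$ and $L\cdot I=2K_X\cdot I>0$.
\end{itemize}
We may arrange either that $K_X$ is ample or that $\Aut(X)$ is trivial.
\end{prop}

\begin{proof}
We realize half of the intersection numbers on a rational surface, and then take a double cover with a very positive branch curve.

\step{1} We construct the rational surface.
In $\PP^1\times\PP^1$, let $C_1$ and $C_3$ be fibers of the two projections. Let $C_2$ be a general curve with $C_1\cdot C_2=162$ and $C_3\cdot C_2=54$; its genus is $161\cdot53=8533$. Blow up the point $C_1\cap C_3$, and then general points of each $C_i$ until $C_i^2=-54e_i$. Call the resulting surface $S$, and keep the names $C_i$ for the strict transforms. Their intersection matrix is
\[
-54\begin{pmatrix}15&-3&0\\-3&60&-1\\0&-1&1\end{pmatrix},
\qquad\text{where}\quad
\begin{pmatrix}15&-3&0\\-3&60&-1\\0&-1&1\end{pmatrix}^{-1}
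=\frac1{876}\begin{pmatrix}59&3&3\\3&15&15\\3&15&891\end{pmatrix}.
\]
It is negative definite. Since the displayed inverse has positive entries, there are a very ample $H$ and positive integers $m_i$ such that $\Xi=H+\sum m_iC_i$ is orthogonal to every $C_i$. The class $\Xi$ is nef and big. We shall use the following observation.
\begin{itemize}
\item[$(*)$] Let $G$ range over a compact set of real classes with $G\cdot C_i>0$ for all $i$. Then $G+N\Xi$ is ample for all large $N$, uniformly in $G$.
\end{itemize}
Indeed, choose $\epsilon>0$ with $(G-\epsilon H)\cdot C_i>0$, and then $N$ with $G-\epsilon H+NH$ ample. Then $G-\epsilon H+N\Xi$ is nonnegative on every curve.

\step{2} We construct $X$.
A combination of exceptional curves gives an integral divisor $\Delta_0$ with
\[
(\Delta_0\cdot C_i)_i=\bigl(54\gamma_i-(K_S+C_i)\cdot C_i\bigr)_i=(24113,\,13160,\,488).
\]
Put $\Delta=\Delta_0+N\Xi$ and $K^+=K_S+\Delta$, for a large integer $N$. Both are ample by $(*)$. The divisor $2\Delta-K_S$ has degrees $47418$, $6016$ and $924$ on the $C_i$. For large $N$ it is the sum of $2H$, a nef divisor, and an effective combination of the $C_i$. So it has degree at least two on every curve, and its square is at least five. By Reider's theorem \cite{Rei88}, these two properties imply that $|2\Delta|$ has no base points.

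Let $X'\to S$ be the double cover branched along a general member of $|2\Delta|$. Its canonical class is the pullback of $K^+$, hence ample. Also $H^1(X',\cO_{X'})=H^1(S,\cO_S)\oplus H^1(S,-\Delta)=0$. The preimages $D_i$ of the $C_i$ are smooth and irreducible, and their sum has simple normal crossings.

We treat two cases, $\iota=0$ and $\iota=1$. If $\iota=0$, put $X=X'$ and $E_x=0$. If $\iota=1$, let $X$ be the blow-up of $X'$ at a general point $x$, with exceptional curve $E_x$. In the second case an automorphism of $X$ descends to the minimal model $X'$ and fixes $x$. As $\Aut(X')$ is finite and $x$ is general, $\Aut(X)$ is trivial. In both cases let $\pi\colon X\to S$ be the projection, so that $K_X=\pi^*K^++E_x$.

\step{3} We choose the polarization.
Let $G_0$ be the rational combination of the $C_i$ with $(2K^++G_0)\cdot C_i=54\ell_i$ for all $i$. Neither $G_0$ nor $K^+\cdot G_0$ depends on $N$.

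The orthogonal complement of the $C_i$ in $N^1(S)_{\mathbb Q}$ is indefinite of rank at least five. By Meyer's theorem \cite[Chapter~IV, Section~3.2]{Ser73}, it contains a class $I_0\neq0$ with $I_0^2=0$. By the Hodge index theorem $\Xi\cdot I_0\ne0$, and we choose the sign so that $\Xi\cdot I_0>0$. Put
\[
L=\pi^*(2K^++G_0+sI_0)-E_x,\qquad I=\pi^*I_0 .
\]
Then (P1) and (P5) hold, and
\[
L\cdot(L-2K_X)=4K^+\cdot G_0+2G_0^2+4sK^+\cdot I_0-3\iota .
\]
Since $K^+\cdot I_0=N\,\Xi\cdot I_0+O(1)$, this vanishes for a rational number $s=O(1/N)$. That choice gives (P2).

\step{4} We verify (P3) and (P4).
For $a\in\square$, the degrees of $L-\sum a_iD_i$ on $D_1,D_2,D_3$, divided by $108$, are at least $\ell_1-3w_2$, $\ell_2-3w_1-w_3$ and $\ell_3-w_2$. These numbers are positive. The degrees of $\Theta$, divided by $108$, are
\[
15+15\sqrt5,\qquad \frac{3326}{27}-6\sqrt5,\qquad 3\sqrt5-5,
\]
which are also positive. By $(*)$, for large $N$ each of the classes in (P3) and (P4) has the form $\pi^*(G+2\Xi)-jE_x$, with $G$ ample and $j\in\{1,2\}$. This proves ampleness if $\iota=0$.

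If $\iota=1$, the hyperplane sections through the image of $x$ give a subsystem of $|\pi^*H-E_x|$ with a single base point, so $\pi^*H-E_x$ is nef. Hence $\pi^*\Xi-E_x$, which has degree zero on each $D_i$, is nef as well. For small $\epsilon>0$, our class is therefore the sum of the ample class $\pi^*G-\epsilon E_x$ and the nef class $2\pi^*\Xi-(j-\epsilon)E_x$.

Finally, $\Theta=N\pi^*\Xi+O(1)$ and $L=2N\pi^*\Xi+O(1)$. So $\Theta\cdot L/\Theta^2\to2$ as $N\to\infty$.
\end{proof}

\begin{cons}\label{cons:Z}
Put $(Z_2,L_2)=(X,L)$. Given $(Z_n,L_n)$, put
\[
Z_{n+1}=Z_n\times\Gamma_{n+1},\qquad L_{n+1}=L_n+F.
\]
Here $\Gamma_{n+1}$ is a smooth projective curve without nontrivial automorphisms, and $F$ is the class of a fiber $Z_n\times\{y\}$. The genus of $\Gamma_{n+1}$ exceeds all genera chosen before, and is as large as required in the proof of Proposition~\ref{prop:comparison}. We write $D_i$ and $I$ also for the pullbacks to $Z_n$, and $L$ for $L_n$.
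\end{cons}

If $\kappa$ is the degree of the canonical class of $\Gamma_{n+1}$, then the constants $c$ of the two pairs satisfy $c_{n+1}=c_n+\kappa$. In particular $c_n>0$. The class $L-\sum a_iD_i$ is ample on $Z_n$ for all $a\in\square$.

\section{Test configurations as paths of nef classes}\label{sec:paths}

In this section $(Z,L)$ is any smooth polarized $n$-fold with $n\geq2$, and $D=\sum D_i$ is a simple normal crossing divisor on $Z$.

\begin{defn}
A \emph{nef path} on $(Z,L)$ consists of a birational morphism $\mu\colon W\to Z$, with $W$ smooth and projective, and effective $\mathbb R$-divisors $B_t$ on $W$ for $t\geq0$. We require that $P_t=\mu^*L-B_t$ be nef and that only finitely many prime divisors occur in the $B_t$. We also require each coefficient of $B_t$ to be a convex piecewise linear function of $t$ which vanishes for large $t$.

Let $a_i(t)$ be the coefficient of the strict transform of $D_i$ in $B_t$. We set
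\[
\theta_t=K_Z+\sum_{i:\,a_i(t)>0}D_i,
\qquad
\Phi_t(P)=n\,\theta_t\cdot P^{n-1}-cP^n .
\]
\end{defn}

The coefficients of $B_t$ are nonincreasing in $t$, and $\Phi_t(P_t)=0$ for large $t$. By the negativity lemma,
\begin{equation}\label{eq:negativity}
B_t-\sum_i a_i(t)\mu^*D_i\ \text{ is effective.}
\end{equation}
All integrals in $t$ below are over $[0,\infty)$.

\begin{prop}\label{prop:path}
To each rational standard form $(\cZ,E)$ one can attach a nef path with the following properties.
\begin{enumerate}
\item $\hat v(E)=\min_{t\geq0}\bigl(t+v(B_t)\bigr)$ for every divisorial valuation $v$ of $Z$.
\item $V\cdot\JJ=\int(L^n-P_t^n)\,dt$.
\item $V\cdot\MM\geq\int\Phi_t(P_t)\,dt$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{1} We construct the path.
Choose $r$ such that $r\cL$ is Cartier and globally generated over $\mathbb A^1$. Its sections over $\mathbb A^1$ form a graded subspace of $H^0(Z,rL)[\tau]$, whose base ideal is a flag ideal
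\[
\fa=\fa_0+\tau\fa_1+\dots+\tau^m\fa_m,\qquad 0\neq\fa_0\subseteq\dots\subseteq\fa_m=\cO_Z .
\]
Each $\cO_Z(rL)\otimes\fa_j$ is globally generated, and $\fa\cO_{\cZ}=\cO_{\cZ}(-rE)$. Put $q=m!$, and for $0\leq j\leq m$ put
\[
\fb_j=\sum_{j_1+\dots+j_q=qj}\fa_{j_1}\cdots\fa_{j_q}.
\]
For any valuation $v$, the number $v(\fb_j)/q$ is the value at $j$ of the convex envelope of $l\mapsto v(\fa_l)$. Indeed, that value is a combination of two of the $v(\fa_l)$, with weights in $q^{-1}\mathbb Z$.

Let $\mu$ be a common log resolution of $D$ and all $\fb_j$. Define $B_{j/r}$ by $\fb_j\cO_W=\cO_W(-qrB_{j/r})$, interpolate linearly, and put $B_t=0$ for $t\geq m/r$. Then $P_t$ is nef, and $t\mapsto v(B_t)$ is the convex envelope of $l/r\mapsto v(\fa_l)/r$. So we have a nef path. Property (1) follows from $r\hat v(E)=\min_l(l+v(\fa_l))$.

\step{2} We compute the energy of a restriction.
Let $Y$ be $Z$, or one of the $D_i$, or a general member of a very ample linear system. Put $p=\dim Y$, and let $\widetilde Y\subseteq W$ and $\mathcal Y\subseteq\cZ$ be the strict transforms of $Y$ and $Y\times\PP^1$. Put $\vol_Y(t)=0$ if $\widetilde Y\subseteq\Supp B_t$, and $\vol_Y(t)=P_t^p\cdot\widetilde Y$ otherwise. We claim that
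\begin{equation}\label{eq:energy}
\cL^{p+1}\cdot\mathcal Y=-(p+1)\int\bigl(L^p\cdot Y-\vol_Y(t)\bigr)\,dt .
\end{equation}

The normalization of $\mathcal Y$ is a semiample test configuration for $(Y,L|_Y)$. Let $k$ be divisible by $r$ and let $0\neq s\in H^0(Y,kL)$. Then $\tau^js$ extends to a section of $k\cL$ over $\mathbb A^1$ if and only if
\[
v(s)+j\geq\frac kr\min_l\bigl(l+v(\fa_l\cO_Y)\bigr)
\]
for all divisorial or trivial valuations $v$ of $Y$. Replace $v$ by all its positive multiples and use Legendre duality. The condition becomes the following: $j\geq0$, the variety $\widetilde Y$ is not contained in $\Supp B_{j/k}$, and $v(s)\geq k\,v(B_{j/k}|_{\widetilde Y})$ for all $v$. The filtered piece of weight $-j$ is therefore $H^0(\widetilde Y,\lfloor kP_{j/k}|_{\widetilde Y}\rfloor)$ when the first two conditions hold, and zero otherwise.

Consequently the Duistermaat--Heckman measure is supported in $(-\infty,0]$, and it gives mass $\vol_Y(t)/(L^p\cdot Y)$ to $[-t,\infty)$ for almost every $t\geq0$ \cite[Theorem~5.3]{BHJ17}. Its barycenter is $\cL^{p+1}\cdot\mathcal Y/((p+1)L^p\cdot Y)$ \cite[Section~7]{BHJ17}. This proves \eqref{eq:energy}. The case $Y=Z$ is (2).

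\step{3} We prove (3).
Let $\mathcal D_i$ be the strict transform of $D_i\times\PP^1$. We have
\begin{equation}\label{eq:discrepancy}
K_{\cZ/\PP^1}-\cZ_0+\cZ_{0,\mathrm{red}}
=\rho^*(K_Z+D)-\sum_i\mathcal D_i+\sum_{\mathcal C}A(\mathcal C)\,\mathcal C .
\end{equation}
Here $\mathcal C$ runs over the components of $\cZ_0$, and $A(\mathcal C)$ is the log discrepancy with respect to the pair $(Z\times\PP^1,\,D\times\PP^1+Z\times\{0\})$. This pair has simple normal crossings, so $A(\mathcal C)\geq0$.

Intersect \eqref{eq:discrepancy} with $\cL^n$ and discard the last sum. Write $K_Z+D$ as a difference of two general very ample divisors, and apply \eqref{eq:energy} to these, to the $D_i$, and to $Z$. The terms that do not involve $t$ cancel, because $nK_Z\cdot L^{n-1}=cL^n$. We obtain
\[
V\cdot\MM\geq\int\Bigl(n(K_Z+D)\cdot P_t^{n-1}-n\sum_i\vol_{D_i}(t)-cP_t^n\Bigr)dt .
\]
If $a_i(t)>0$, then $\vol_{D_i}(t)=0$. If $a_i(t)=0$, then $\vol_{D_i}(t)\leq\mu^*D_i\cdot P_t^{n-1}$. This gives (3).
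\end{proof}

\begin{lem}\label{lem:J}
A real test configuration with $\JJ=0$ is trivial.
\end{lem}

\begin{proof}
Suppose that $E\neq0$. Then $\hat v(E)>2\epsilon$ for some divisorial valuation $v$ and some $\epsilon>0$. Take rational approximations $E_j\to E$. By Proposition~\ref{prop:path}(1), their paths satisfy $v(B_t)\geq\epsilon$ for $t\leq\epsilon$ and large $j$.

By Izumi's inequality there are a point $z\in Z$ and $\epsilon'>0$ such that any section of $kL$ with $v\geq k\epsilon$ vanishes to order at least $k\epsilon'$ at $z$. Shrinking $\epsilon'$ below the Seshadri constant of $L$ at $z$, we get $P_t^n\leq L^n-\epsilon'^n$ for $t\leq\epsilon$. Proposition~\ref{prop:path}(2) now gives $V\cdot\JJ\geq\epsilon\epsilon'^n>0$ in the limit.
\end{proof}

\section{Reduction to the three divisors}\label{sec:comparison}

For a nef path on $Z_n$, put
\[
\bar a_i(t)=\min\{a_i(t),w_i\},\qquad A_t=L-\sum_i\bar a_i(t)D_i .
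\]
The class $A_t$ is ample, and $A_t-P_t$ is effective by \eqref{eq:negativity}. The purpose of this section is to replace $P_t$ by $A_t$.

\begin{prop}\label{prop:comparison}
If the genera in Construction~\ref{cons:Z} grow fast enough, then for each $n\geq2$ there is $\delta_n>0$ such that every nef path on $(Z_n,L)$ satisfies
\begin{equation}\label{eq:comparison}
\int\bigl(\Phi_t(P_t)-\Phi_t(A_t)\bigr)\,dt\geq\delta_n\int(A_t^n-P_t^n)\,dt .
\end{equation}
\end{prop}

\subsection{The surface}

\begin{proof}[Proof of Proposition~\ref{prop:comparison} for $n=2$]
Put $N_t=\mu^*A_t-P_t$ and $\nu(t)=\Theta\cdot N_t$. The coefficient of $D_i$ in $\mu_*N_t$ is $(a_i(t)-w_i)_+$, and its other coefficients are those of $\mu_*B_t$. As $\Theta$ is ample, $\nu$ is nonnegative, convex and piecewise linear, and it vanishes for large $t$. Moreover $\nu(0)\leq\Theta\cdot A_0\leq\Theta\cdot L$. We claim that
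\begin{equation}\label{eq:twothirds}
\int\nu^2\,dt\leq\frac23\,\nu(0)\int\nu\,dt .
\end{equation}
Indeed, the inverse function $t(s)$ on $(0,\nu(0)]$ is a nonnegative combination of functions $(y-s)_+$ with $y\leq\nu(0)$. We have $\int\nu\,dt=\int t(s)\,ds$ and $\int\nu^2\,dt=\int2s\,t(s)\,ds$. For $(y-s)_+$ these two integrals are $y^2/2$ and $y^3/3$, and \eqref{eq:twothirds} follows.

The class
\[
A_t-\theta_t-\Theta=\sum_i\bigl(w_i-\bar a_i(t)\bigr)D_i+\sum_{i:\,a_i(t)=0}D_i
\]
is an effective combination of those $D_i$ with $a_i(t)<w_i$. None of these is a component of $\mu_*N_t$. Hence $(A_t-\theta_t)\cdot N_t\geq\nu(t)$. By the Hodge index theorem, $N_t^2\leq\nu(t)^2/\Theta^2$. Choose $b$ such that $b\Theta-(L-\sum a_iD_i)$ is nef for all $a\in\square$. For $0<\delta<1$ we obtain
\begin{align*}
\Phi_t(P_t)-\Phi_t(A_t)-\delta(A_t^2-P_t^2)
&=2(A_t-\theta_t)\cdot N_t-2\delta A_t\cdot N_t-(1-\delta)N_t^2\\
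&\geq2(1-\delta b)\nu(t)-\nu(t)^2/\Theta^2 .
\end{align*}
By \eqref{eq:twothirds}, the integral of the last expression is nonnegative as soon as $1-\delta b\geq\Theta\cdot L/(3\Theta^2)$. By (P4), this holds for small $\delta$.
\end{proof}

\subsection{Two estimates for products}

The first lemma is an algebraic form of the Cauchy--Schwarz estimates familiar from pluripotential theory.

\begin{lem}\label{lem:hodge}
Let $n\geq2$ and $\eta>0$. There is a constant $C=C(n,\eta)$ such that any nef classes $Q'\leq Q\leq A$ with $Q^n>0$ on a smooth projective $n$-fold satisfy
\[
A\cdot(Q^{n-1}-Q'^{n-1})\leq\eta(A^n-Q^n)+C\frac{A^n}{Q^n}(Q^n-Q'^n).
\]
\end{lem}

\begin{proof}
Put $R=(Q+Q')/2$, $U=Q-Q'$ and $N=A-R$. The classes $U$ and $N$ are pseudoeffective. Put
\[
x=A^n-Q^n,\qquad y=Q^n-Q'^n,\qquad \lambda=A^n/R^n,
\]
so that $1\leq\lambda\leq2^nA^n/Q^n$. Write $(\alpha,\alpha')=\alpha\cdot\alpha'\cdot R^{n-2}$. Expanding $R^{n-1}$ gives $(U,R)\leq y$, and monotonicity gives $(N,R)\leq A^n-R^n\leq x+y$.

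By the Hodge index theorem, the form
\[
q(\alpha,\alpha')=(\alpha,R)(\alpha',R)/R^n-(\alpha,\alpha')
\]
is positive semidefinite. We have $(U,R)\leq2R^n$ and $-(U,U)\leq(U,Q')\leq2(U,R)$, so $q(U,U)\leq4y$. We have $-(N,N)\leq(N,R)$, so $q(N,N)\leq(N,R)(A,R)/R^n\leq\lambda(x+y)$. By the Cauchy--Schwarz inequality,
\[
(U,A)=\frac{(U,R)(A,R)}{R^n}-q(U,N)\leq\lambda y+2\sqrt{\lambda y(x+y)} .
\]
The left side of the asserted inequality equals $A\cdot U\cdot\sum_{i=0}^{n-2}Q^iQ'^{n-2-i}$, which is at most $2^{n-2}(U,A)$. To finish, use $2\sqrt{\lambda y(x+y)}\leq\eta'(x+y)+\lambda y/\eta'$ with $\eta'=2^{2-n}\eta$.
\end{proof}

\begin{lem}\label{lem:fiber}
Let $Z$ be a smooth projective variety of dimension $n\geq2$, and let $A$ be an ample real class on $Z$. Let $\Gamma$ be a smooth projective curve, and $F$ the class of a fiber of $Z\times\Gamma\to\Gamma$. Let $P\leq A+F$ be a nef class on a smooth birational model dominating $Z\times\Gamma$. For a class $\theta$ on $Z$, put
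\[
v=F\cdot P^n,\qquad G=(n+1)v-P^{n+1},\qquad d(\theta)=n\,\theta\cdot F\cdot P^{n-1}-\theta\cdot P^n .
\]
\begin{enumerate}
\item We have $G\geq0$ and $d(A)\leq nA^n$. Also $d(\theta)\geq0$ for every nef $\theta$.
\item For each $\eta>0$ there is $C=C(n,\eta)$ such that, if $v>0$,
\[
d(A)\leq\eta(A^n-v)+C\frac{A^n}{v}\,G .
\]
\end{enumerate}
Here $A^n$ is computed on $Z$.
\end{lem}

\begin{proof}
(1) If $G<0$, then $P-F$ is big by Siu's inequality. This is impossible, because $P-F\leq A$ and $A$ is pulled back from $Z$. For very ample $\theta$, the same argument on the preimage of a very general member of $|\theta|$ gives $d(\theta)\geq0$. The nef case follows by linearity and continuity. Finally, $d(A)\leq nA\cdot F\cdot P^{n-1}\leq nA^n$.

(2) Fix a positive integer $m$, and put $h=1/m$ and $P_0=P$. As long as $P_k-hF$ is big, use Fujita approximation to choose a nef class $P_{k+1}\leq P_k-hF$ on a higher model with
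\[
P_{k+1}^{n+1}\geq\vol(P_k-hF)-h^2 .
\]
Since $P_k\leq A+(1-kh)F$, the process stops at some index $k_0<m$. Put $P_k=0$ for $k_0<k\leq m$, and set
\[
v_k=F\cdot P_k^n,\qquad \alpha_k=A\cdot F\cdot P_k^{n-1}.
\]
For $0\leq k<m$, Siu's inequality and monotonicity give
\[
P_k^{n+1}-P_{k+1}^{n+1}\leq(n+1)hv_k+h^2,
\qquad
A\cdot P_k^n\geq A\cdot P_{k+1}^n+nh\alpha_{k+1}.
\]
Summing over $k$, we find
\[
h\sum_{k=0}^{m-1}(v-v_k)\leq\frac{G+h}{n+1},
\qquad
d(A)\leq nh\sum_{k=0}^{m-1}(\alpha_0-\alpha_k)+nh\alpha_0 .
\]
On a very general fiber over $\Gamma$ we have $P_k\leq P\leq A$. There Lemma~\ref{lem:hodge}, with $\eta/n$ in place of $\eta$, gives
\[
\alpha_0-\alpha_k\leq\frac\eta n(A^n-v)+C\frac{A^n}{v}(v-v_k).
\]
Substitute this in the bound for $d(A)$ and let $m\to\infty$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:comparison} for $n>2$]
Assume \eqref{eq:comparison} on $Z=Z_n$ with constant $\delta$. Let $Z'=Z\times\Gamma$, where the canonical class of $\Gamma$ has degree $\kappa$. We mark objects on $Z'$ with a prime.

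\step{1} We restrict to a fiber.
A nef path $P_t$ on $Z'$ restricts to a nef path $Q_t$ on a general fiber $Z$, with the same functions $a_i$. We have $A_t'=A_t+F$, $\theta'_t=\theta_t+\kappa F$ and $c'=c+\kappa$. Let $v_t=Q_t^n$, $G_t$ and $d_t$ be the quantities of Lemma~\ref{lem:fiber} for $P_t$ and $A_t$, and put $r_t=A_t^n-v_t\geq0$. Direct expansion gives
\begin{align}
\Phi'_t(A'_t)&=(n+1)\Phi_t(A_t),\label{eq:product}\\
\Phi'_t(P_t)&=(n+1)\Phi_t(Q_t)-(n+1)d_t(\theta_t)+(c+\kappa)G_t,\notag\\
A_t'^{\,n+1}-P_t^{n+1}&=(n+1)r_t+G_t .\notag
\end{align}
The classes $A_t$ lie in a fixed compact subset of the ample cone, and $\theta_t$ lies in a fixed finite set. So there is $b>0$, depending only on $Z$, such that $bA_t-\theta_t$ is always nef. Then $d_t(\theta_t)\leq b\,d_t(A_t)$ by Lemma~\ref{lem:fiber}(1). By the induction hypothesis,
\begin{equation}\label{eq:induct}
\int\bigl(\Phi'_t(P_t)-\Phi'_t(A'_t)\bigr)dt
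\geq(n+1)\int\bigl(\delta r_t-b\,d_t(A_t)\bigr)dt+\kappa\int G_t\,dt .
\end{equation}

\step{2} We bound the integral of $d_t(A_t)$.
Let $2v_*>0$ be the minimum of $(L-\sum a_iD_i)^n$ over $a\in\square$. The function $t\mapsto v_t^{1/n}$ is continuous, concave and nondecreasing. Let $t_*$ be the first time at which $v_t\geq v_*$. For $t<t_*$ we have $r_t\geq v_*$, so $t_*\leq v_*^{-1}\int r_t\,dt$.

Fix $0<\zeta<1$. By concavity, $v_t\geq\zeta^nv_*$ for $t\geq\zeta t_*$. We use Lemma~\ref{lem:fiber}(2) for these $t$, and the bound $d_t(A_t)\leq nV$ for $t<\zeta t_*$. This gives
\[
\int d_t(A_t)\,dt\leq\Bigl(\eta+\frac{nV\zeta}{v_*}\Bigr)\int r_t\,dt+\frac{C(n,\eta)V}{\zeta^nv_*}\int G_t\,dt .
\]

\step{3} We choose the genus.
First choose $\eta$ and $\zeta$ with $b(\eta+nV\zeta/v_*)\leq\delta/2$. Then require
\[
\kappa\geq\frac\delta2+\frac{(n+1)\,b\,C(n,\eta)V}{\zeta^nv_*}.
\]
This condition depends neither on the path nor on $\Gamma$ beyond its genus. The right side of \eqref{eq:induct} is now at least $\frac\delta2\int((n+1)r_t+G_t)\,dt$. This is \eqref{eq:comparison} on $Z'$, with constant $\delta/2$.
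\end{proof}

\section{The reduced functional}\label{sec:reduced}

For a nef path on $Z_n$ and $x\geq0$, let $f_i(x)$ be the length of the interval $\{t\geq0: a_i(t)>x\}$. The function $f_i$ is inverse to $a_i$. It is convex and piecewise linear, and it vanishes for large $x$. For continuous functions $f_i$ on $[0,w_i]$, define
\begin{align*}
\mathcal I_i(f_i)&=\ell_if_i(0)+\int_0^{w_i}(\beta_i+e_ix)f_i(x)\,dx,\\
T_i&=\int_0^{w_i}\!\!\int_0^{w_{i+1}}\min\{f_i(x),f_{i+1}(y)\}\,dy\,dx\\
&\qquad+\int_0^{w_i}\min\{f_i(x),f_{i+1}(0)\}\,dx
+\int_0^{w_{i+1}}\min\{f_i(0),f_{i+1}(y)\}\,dy,\\
\cR(f)&=\mathcal I_1(f_1)+\mathcal I_2(f_2)+\mathcal I_3(f_3)-3T_1-T_2 .
\end{align*}

\begin{lem}\label{lem:R}
Every nef path on $Z_n$ satisfies $\int\Phi_t(A_t)\,dt=108\,n!\,\cR(f)$.
\end{lem}

\begin{proof}
By \eqref{eq:product}, it suffices to treat $n=2$. By (P1) and (P2),
\[
\frac{\Phi_t(A_t)}{216}
=\sum_{i:\,a_i>0}\Bigl(\ell_i+\beta_i\bar a_i+\frac{e_i}2\bar a_i^2\Bigr)
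-\sum_{i:\,a_i>0,\ a_{i+1}>0}k_i\,(\bar a_i\bar a_{i+1}+\bar a_i+\bar a_{i+1}),
\]
where all functions are evaluated at $t$. For $x<w_i$, the conditions $\bar a_i(t)>x$ and $t<f_i(x)$ are equivalent. Integrate in $t$ and apply Fubini's theorem.
\end{proof}

For $i=1,2$ we define $z_i$ and $\xi_i=w_i-z_i$ by
\[
z_1=3\sqrt5-\tfrac53,\qquad \xi_1=\tfrac{35}3-2\sqrt5,\qquad
z_2=16-6\sqrt5,\qquad \xi_2=6\sqrt5-10 .
\]
Thus $5<z_1<6$, $7<\xi_1<\frac{15}2$, $2<z_2<3$ and $3<\xi_2<\frac72$.

\begin{prop}\label{prop:R}
Let $f_i$ be a convex piecewise linear function on $[0,w_i]$, for $i=1,2,3$. Then $\cR(f)\geq0$. If moreover $f_i\geq0$ and $f_i(w_i)=0$ for all $i$, then $\cR(f)=0$ if and only if
\begin{equation}\label{eq:ray}
f_i(x)=\sigma_i(w_i-x),\qquad \sigma_1z_1=\sigma_2w_2,\qquad \sigma_2z_2=\sigma_3w_3,
\end{equation}
for some $\sigma_1,\sigma_2,\sigma_3\geq0$.
\end{prop}

\begin{proof}
We bound $\cR$ below by a sum of three linear functionals, and show that each of them is nonnegative on convex functions.

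\step{1} We linearize the minima.
Cut the rectangle $[0,w_i]\times[0,w_{i+1}]$ along the segment from $(\xi_i,0)$ to $(w_i,w_{i+1})$. On the triangle to the right of the segment, bound $\min\{f_i(x),f_{i+1}(y)\}$ by $f_i(x)$. On the rest of the rectangle, bound it by $f_{i+1}(y)$. Use the same rule on the edges $y=0$ and $x=0$. We obtain
\begin{equation}\label{eq:cut}
T_i\leq U_i(f_i)+U_i'(f_{i+1}),
\end{equation}
where
\begin{align*}
U_i(f)&=\int_{\xi_i}^{w_i}\Bigl(1+\frac{w_{i+1}(x-\xi_i)}{z_i}\Bigr)f(x)\,dx,\\
U_i'(f)&=\xi_if(0)+\int_0^{w_{i+1}}\Bigl(1+\xi_i+\frac{z_ix}{w_{i+1}}\Bigr)f(x)\,dx .
\end{align*}
Hence $\cR(f)\geq\sum_i\Lambda_i(f_i)$, with
\[
\Lambda_1=\mathcal I_1-3U_1,\qquad
\Lambda_2=\mathcal I_2-3U_1'-U_2,\qquad
\Lambda_3=\mathcal I_3-U_2' .
\]

\step{2} We show that each $\Lambda_i$ vanishes on affine functions.
Integration gives
\begin{align*}
\mathcal I_i(1)&=\ell_i+\beta_iw_i+\tfrac12e_iw_i^2,&
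\mathcal I_i(x)&=\tfrac12\beta_iw_i^2+\tfrac13e_iw_i^3,\\
U_i(1)&=z_i\bigl(1+\tfrac12w_{i+1}\bigr),&
U_i(x)&=w_iU_i(1)-\tfrac16z_i^2(3+w_{i+1}),\\
U_i'(1)&=\xi_i+w_{i+1}\bigl(1+\xi_i+\tfrac12z_i\bigr),&
U_i'(x)&=w_{i+1}^2\bigl(\tfrac12(1+\xi_i)+\tfrac13z_i\bigr).
\end{align*}
We substitute the data of Set-up~\ref{setup:data}, using
\begin{gather*}
w_1^2=105+20\sqrt5,\qquad w_1^3=1150+305\sqrt5,\qquad w_3^2=46+6\sqrt5,\\
z_1^2=\tfrac{430}9-10\sqrt5,\qquad z_2^2=436-192\sqrt5 .
\end{gather*}
The resulting values are as follows.
\[
\begin{array}{c|cc}
&f=1&f=x\\ \hline
\mathcal I_1&36\sqrt5-20&385\sqrt5-235\\
3U_1&36\sqrt5-20&385\sqrt5-235\\ \hline
\mathcal I_2&227&2062/3\\
3U_1'&248-15\sqrt5&624\\
U_2&15\sqrt5-21&190/3\\ \hline
\mathcal I_3&34+6\sqrt5&205/3+51\sqrt5\\
U_2'&34+6\sqrt5&205/3+51\sqrt5
\end{array}
\]
Therefore $\Lambda_i(1)=\Lambda_i(x)=0$ for $i=1,2,3$.

\step{3} We show that $\Lambda_i(f)>0$ if $f$ is convex and not affine.
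The functional $\Lambda_i(f)$ is a multiple of $f(0)$ plus an integral $\int_0^{w_i}g_if\,dx$. The densities $g_i$ behave as follows.
\begin{itemize}
\item On $[0,\xi_1]$ we have $g_1=15x-114<0$. On $(\xi_1,w_1]$ the function $g_1$ is affine, with slope $15-18/z_1>0$.
\item On $[0,\xi_2]$ we have $g_2\leq\beta_2+60\xi_2-3(1+\xi_1)<-201+210-24<0$. On $(\xi_2,w_2]$ the function $g_2$ is affine, with slope $60-z_1/2-w_3/z_2>0$.
\item The function $g_3$ is affine, with slope $1-z_2/w_3>0$.
\end{itemize}
Since $\int xg_i\,dx=\Lambda_i(x)=0$, there is $y_i\in(0,w_i)$ such that $g_i<0$ on $(0,y_i)$ and $g_i>0$ on $(y_i,w_i)$. Put
\[
F_i(y)=\Lambda_i\bigl((x-y)_+\bigr)=\int_y^{w_i}(x-y)g_i(x)\,dx .
\]
Then $F_i>0$ on $[y_i,w_i)$. On $[0,y_i]$ the function $F_i$ is concave, because $F_i''=g_i$, and $F_i(0)=0$. So $F_i>0$ on all of $(0,w_i)$. A convex piecewise linear function is an affine function plus a positive combination of functions $(x-y)_+$ with $0<y<w_i$. This proves the claim, and hence $\cR(f)\geq0$.

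\step{4} We determine the equality case.
By the previous steps, $\cR(f)=0$ exactly when every $f_i$ is affine and equality holds in \eqref{eq:cut} for $i=1,2$. Under the additional hypotheses, the first condition means that $f_i=\sigma_i(w_i-x)$ with $\sigma_i\geq0$. Equality in \eqref{eq:cut} means that $f_i(x)-f_{i+1}(y)$ is nonpositive on the triangle and nonnegative on the rest of the rectangle. This forces $f_i(\xi_i)=f_{i+1}(0)$, that is, $\sigma_iz_i=\sigma_{i+1}w_{i+1}$. Conversely, under this relation
\[
f_i(x)-f_{i+1}(y)=\sigma_{i+1}\Bigl(y-\frac{w_{i+1}(x-\xi_i)}{z_i}\Bigr),
\]
which has the required signs.
\end{proof}

\begin{rem}
The intersection numbers of $X$ must be rational, so the irrational parts of the six identities in Step~2 have to cancel. The table shows how this happens at the middle curve: its two neighbors contribute $-15\sqrt5$ and $+15\sqrt5$. This is the reason for using a chain of three curves.
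\end{rem}

\section{Proof of Theorem B}\label{sec:B}

Let $(Z,L)=(Z_n,L_n)$, and let $(\cZ,E)$ be a real test configuration in standard form. Choose rational standard forms $(\cZ,E_j)$ with $E_j\to E$. We attach an index $j$ to their invariants and to the data of their nef paths.

\step{1} We prove nonnegativity.
Proposition~\ref{prop:path}(3), Proposition~\ref{prop:comparison} and Lemma~\ref{lem:R} give
\begin{equation}\label{eq:master}
V\cdot\MM_j\geq108\,n!\,\cR(f_j)+\delta_n\int(A_{j,t}^n-P_{j,t}^n)\,dt .
\end{equation}
The first term on the right is nonnegative by Proposition~\ref{prop:R}, and so is the second. Hence $\DF\geq\MM=\lim_j\MM_j\geq0$.

\step{2} We show that the functions $f_{j,i}$ converge to functions with rational slopes.
For $s\geq0$, let $\hat v_{i,s}$ be the Gauss extension of $s\ord_{D_i}$. Let $\mathcal C$ be a $\rho$-exceptional component of $\cZ_0$. Then $\mathcal C$ is a rational multiple of a difference of two divisors that define rational standard forms. The value of $\hat v_{i,s}$ on a flag ideal is a minimum of finitely many affine functions of $s$ with integer coefficients. So $s\mapsto\hat v_{i,s}(\mathcal C)$ is piecewise linear, with finitely many break points, all rational. It takes values in $[0,1]$, because $\hat v_{i,s}(\cZ_0)=1$.

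It follows that $h_i(s)=\hat v_{i,s}(E)$ is bounded and piecewise linear, with rational break points. It also follows that $h_{j,i}(s)=\hat v_{i,s}(E_j)$ converges to $h_i(s)$ uniformly on $[0,\infty)$. By Proposition~\ref{prop:path}(1),
\[
h_{j,i}(s)=\min_{t\geq0}\bigl(t+s\,a_{j,i}(t)\bigr)=\min_{x\geq0}\bigl(f_{j,i}(x)+sx\bigr).
\]
By Legendre duality, $f_{j,i}(x)=\sup_{s\geq0}(h_{j,i}(s)-sx)$. Therefore $f_{j,i}$ converges uniformly on $[0,\infty)$ to
\[
f_i(x)=\sup_{s\geq0}\bigl(h_i(s)-sx\bigr).
\]
This supremum is attained at $s=0$ or at a break point of $h_i$. So $f_i$ is nonnegative, convex and piecewise linear, and all its slopes are rational.

\step{3} We treat the equality case.
Suppose that $\MM=0$. By \eqref{eq:master},
\begin{equation}\label{eq:limits}
\cR(f)=0,\qquad \int(A_{j,t}^n-P_{j,t}^n)\,dt\to0 .
\end{equation}
By \eqref{eq:negativity},
\[
A_{j,t}^n-P_{j,t}^n\geq(A_{j,t}-P_{j,t})\cdot A_{j,t}^{n-1}
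\geq\sum_i\bigl(a_{j,i}(t)-w_i\bigr)_+\,D_i\cdot A_{j,t}^{n-1}.
\]
The numbers $D_i\cdot A_{j,t}^{n-1}$ have a positive lower bound. Hence
\[
\int_{w_i}^\infty f_{j,i}\,dx=\int\bigl(a_{j,i}(t)-w_i\bigr)_+\,dt\to0,
\]
and so $f_i$ vanishes on $[w_i,\infty)$. By Proposition~\ref{prop:R}, $f$ has the form \eqref{eq:ray}. In particular
\[
\sigma_2=\Bigl(\frac{\sqrt5}2-\frac5{18}\Bigr)\sigma_1 .
\]
By Step~2, both $\sigma_1$ and $\sigma_2$ are rational. Thus $\sigma_1=\sigma_2=0$, and then $\sigma_3=0$. So $f=0$.

Finally, $L^n-A_{j,t}^n\leq n\sum_i\bar a_{j,i}(t)\,D_i\cdot L^{n-1}$, and $\int\bar a_{j,i}\,dt=\int_0^{w_i}f_{j,i}\,dx\to0$. Together with \eqref{eq:limits} and Proposition~\ref{prop:path}(2), this gives $\JJ=\lim_j\JJ_j=0$. By Lemma~\ref{lem:J}, the configuration is trivial. \qed

\section{Vanishing of the Donaldson--Futaki quotient}\label{sec:C}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
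We approximate the ray \eqref{eq:ray} by monomial flag ideals.

\step{1} We construct the test configurations.
Fix a solution of \eqref{eq:ray} with all $\sigma_i>0$, and put $u_i=\sigma_iw_i$. Choose positive rational numbers $u_{j,i}\to u_i$ and $w_{j,i}\to w_i$, with $w_{j,i}\leq w_i$. Put
\[
a_{j,i}(t)=w_{j,i}\Bigl(1-\frac t{u_{j,i}}\Bigr)_+,\qquad A_{j,t}=L-\sum_ia_{j,i}(t)D_i .
\]
For sufficiently divisible $r$, consider the flag ideal
\[
\fa=\sum_{t\in\{0,u_{j,1},u_{j,2},u_{j,3}\}}\tau^{rt}\,\cO_Z\Bigl(-r\sum_ia_{j,i}(t)D_i\Bigr).
\]
The classes $A_{j,t}$ are ample, so we may assume that $\cO(rL)\otimes\fa$ is globally generated on $Z\times\mathbb A^1$. A resolution of the normalized blow-up of $\fa$, with $\fa\cO_{\cZ}=\cO_{\cZ}(-rE)$, is then a rational standard form. Let $\mathcal T_j$ be the corresponding test configuration.

\step{2} We compute their invariants.
The proof of Proposition~\ref{prop:path} applies to $\fa$. The functions $a_{j,i}$ are convex, with break points among the $u_{j,i}$. So the associated path is $P_t=\mu^*A_{j,t}$.

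Both inequalities in Step~3 of that proof are now equalities. For the second, this is the projection formula. For the first, note that $\fa$ is monomial in $\tau$ and in local equations of the $D_i$. Hence every component of the central fiber of its normalized blow-up has log discrepancy zero. Every other component $\mathcal C$ of $\cZ_0$ is contracted on the normalized blow-up, so $\mathcal C\cdot\cL^n=0$. Therefore
\begin{equation}\label{eq:exact}
V\cdot\MM(\mathcal T_j)=\int\Phi_t(A_{j,t})\,dt=108\,n!\,\cR(f_j),
\qquad
V\cdot\JJ(\mathcal T_j)=\int(L^n-A_{j,t}^n)\,dt .
\end{equation}
The functions $f_{j,i}(x)=u_{j,i}(1-x/w_{j,i})_+$ converge uniformly to $\sigma_i(w_i-x)_+$. So $\MM(\mathcal T_j)\to0$ by Proposition~\ref{prop:R}, while $\JJ(\mathcal T_j)$ has a positive limit. Theorem~\ref{thm:known}(1) and Theorem~\ref{thm:B} now give (1).

\step{3} We perturb the polarization.
Let $I$ be as in (P5), and put $L_\epsilon=L+\epsilon I$. For small rational $\epsilon>0$, the classes $L_\epsilon-\sum a_iD_i$ with $a\in\square$ are ample. So Step~1 also produces test configurations for $(Z,L_\epsilon)$, and $\MM$ is again computed by the integral in \eqref{eq:exact}. We denote the new integrand by $\Phi_t^\epsilon(A_{j,t}+\epsilon I)$.

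On the surface $X$, the constant $c$ for $L_\epsilon$ is
\[
c_\epsilon=\frac{L^2+\epsilon L\cdot I}{L^2+2\epsilon L\cdot I}<1 .
\]
Since $I\cdot D_i=0$, we have on $X$
\[
\Phi^\epsilon_t(A_{j,t}+\epsilon I)=\Phi_t(A_{j,t})-(1-c_\epsilon)(L^2-A_{j,t}^2).
\]
By \eqref{eq:product}, the integrand on $Z_n$ is $n!/2$ times this expression. As $j\to\infty$, the integral of the first term tends to zero, and that of $L^2-A_{j,t}^2$ has a positive limit. So $\MM<0$ for large $j$. Theorem~\ref{thm:known}(1) gives a test configuration with $\DF<0$, which proves (2).
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

Let $(Z,L)=(Z_n,L_n)$, with the genera chosen as in Proposition~\ref{prop:comparison}. Rescaling $L$ affects none of the assertions of Theorems~\ref{thm:A}--\ref{thm:C}, so we may assume that $L$ is integral. The variety $Z$ is of general type, and hence $\Aut(Z)$ is finite. If $K_X$ is ample, then so is $K_Z$.

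Suppose instead that $\Aut(X)$ is trivial. Since $H^1(X,\cO_X)=0$, the Albanese map of $Z$ has image $\prod_{j=3}^n\Gamma_j$, and every automorphism of $Z$ descends to this product. The curves $\Gamma_j$ have distinct genera at least two and no nontrivial automorphisms, so the induced automorphism is the identity. The automorphism of $Z$ then acts on each fiber $X$, and is therefore trivial. This proves (1).

Assertion (2) is the special case of Theorem~\ref{thm:B} for test configurations.

By Theorem~\ref{thm:C}(1) and Theorem~\ref{thm:known}(2), the class $c_1(L)$ contains no cscK metric. As $Z$ has no nonzero holomorphic vector fields, every extremal metric on $Z$ is cscK. This proves (3). \qed

\end{document}
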